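\documentclass[a4paper]{article}

\usepackage{amsmath}
\usepackage{amssymb}
\usepackage{amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{defn}[theorem]{Definition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{examples}[theorem]{Examples}
\newtheorem{thm}{Theorem}
\newtheorem{cor}[thm]{Corollary}

\DeclareMathOperator{\colim}{colim}
\DeclareMathOperator{\map}{Map}
\DeclareMathOperator{\im}{im}
\DeclareMathOperator{\Tel}{Tel}
\DeclareMathOperator{\gr}{gr}
\DeclareMathOperator{\BAR}{Bar}
\DeclareMathOperator{\Free}{Free}
\DeclareMathOperator{\Lie}{Lie}

\newcommand{\m}[1]{\mathcal{#1}}
\newcommand{\LL}{\mathbb{L}}
\newcommand{\DD}{\mathbb{D}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\fin}{\m{S}_*^{\mathrm{fin}}}
\newcommand{\rkn}{\widetilde{K}(n)}
\newcommand{\co}{\colon\thinspace}

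\numberwithin{equation}{section}

\begin{document}

\title{Stable and Unstable Periodic Homotopy\\of Iterated Suspensions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\maketitle

\begin{abstract}
We determine the unstable \(v_n\)-periodic homotopy groups, with
coefficients in a finite complex, of every \(h\)-fold suspension,
where \(h\) depends only on the coefficients.  At every prime and
every positive height they are the stable periodic homotopy groups of
the free spectral Lie algebra on the suspension spectrum.  The proof
rests on a splitting, valid for all spaces, which exhibits the
Bousfield-Kuhn functor with coefficients as the image of a fixed
iterate of the homology suspension.
\end{abstract}

\section{Introduction}
\label{sec:intro}

Fix a prime \(p\) and a height \(n \ge 1\).  A based space has both
stable and unstable \(v_n\)-periodic homotopy groups.  The former
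constitute a homology theory.  The latter do not, and one would like
to express them in stable terms.

To make this precise, let \(L\) be localisation with respect to the
telescope \(T(n)\).  We shall compare three \(T(n)\)-local spectra
attached to a based space \(X\):
\begin{enumerate}
\item The suspension spectrum \(L \Sigma^\infty X\), which carries the
stable periodic homotopy groups of \(X\).

\item The value \(\Phi X\) of the Bousfield-Kuhn functor, which
carries the unstable ones.

\item The free spectral Lie algebra on \(L \Sigma^\infty X\),
\[
  \LL(X) = L \bigvee_{r \ge 1}
  \big(\partial_r \wedge \Sigma^\infty X^{\wedge r}\big)_{h \Sigma_r},
\]
where \(\partial_r\) is the \(r\)th Goodwillie derivative of the
identity functor.
\end{enumerate}

The third of these is a functor of the first.  In rational homotopy
theory the homotopy groups of a simply connected suspension form a
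free Lie algebra on its reduced homology.  The literal periodic
analogue, that \(\Phi X \simeq \LL(X)\) for a suspension \(X\), fails
for odd spheres of every dimension.  Our main theorem is that the
analogue does hold with coefficients, after a number of suspensions
which is independent of the space.

\begin{thm}
\label{th:main}
Let \(V\) be a finite \(p\)-local spectrum of type \(n\).  There is an
integer \(h\), depending only on \(V\), and an equivalence of spectra
\[
  V \wedge \Phi(\Sigma^h K) \simeq V \wedge \LL(\Sigma^h K),
\]
natural in the based space \(K\).  It splits the Goodwillie tower of
the left-hand side.
\end{thm}

There is no hypothesis of finiteness, connectivity or chromatic type
on \(K\).  The number \(h\) can be made explicit.  Let \(B\) be a
finite based complex of type \(n\) with a \(v_n\)-self-map
\(v \co \Sigma^d B \to B\), and put
\begin{equation}
\label{eq:w}
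  w(B) = \sum_e (1 + \dim e),
\end{equation}
where \(e\) runs over the cells other than the basepoint.

\begin{cor}
\label{cor:groups}
If \(X = \Sigma^h K\) with \(h \ge 2 w(B) - 1\), then
\[
  v^{-1} \pi_*(X; B) \cong \bigoplus_{r \ge 1} v^{-1} \pi_*
  \big( (\partial_r \wedge \Sigma^\infty X^{\wedge r})_{h \Sigma_r};
  B \big).
\]
In particular, these unstable groups depend only on the spectrum
\(L \Sigma^\infty X\), and they contain the stable groups as a direct
summand.
\end{cor}

The right-hand side is a sum, whereas the limit of a split Goodwillie
tower is a product.  So the theorem computes these groups even when
the tower fails to converge.  That is the usual situation: for \(p\)
odd and \(K\) finite we show that the tower converges exactly when
\(\rkn_*(K)\) has dimension at most one.

We deduce theorem~\ref{th:main} from a result about arbitrary spaces.
Evaluation of loops defines a tower
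\[
  L \Sigma^\infty X \xleftarrow{\ \sigma\ }
  \Sigma L \Sigma^\infty \Omega X \xleftarrow{\ \sigma\ }
  \Sigma^2 L \Sigma^\infty \Omega^2 X \xleftarrow{\ \sigma\ } \dotsb
\]
whose maps induce the homology suspension.

\begin{thm}
\label{th:all}
For every based space \(X\) there is a natural equivalence
\[
  \Phi X \simeq \lim_k \Sigma^k L \Sigma^\infty \Omega^k X.
\]
For each finite \(p\)-local spectrum \(V\) of type \(n\) there is an
integer \(m\), independent of \(X\), such that \(\sigma^m\) factors
naturally as
\[
  V \wedge \Sigma^{2m} L \Sigma^\infty \Omega^{2m} X \to
  V \wedge \Phi X \to
  V \wedge \Sigma^{m} L \Sigma^\infty \Omega^{m} X,
\]
a split epimorphism followed by a split monomorphism.  The same holds
with \(K(n)\) in place of \(V\), so that
\[
  K(n)_* (\Phi X) \cong
  \im \big( \rkn_{*-2m}(\Omega^{2m} X) \to \rkn_{*-m}(\Omega^m X) \big).
\]
\end{thm}

Thus only boundedly many loop spaces of \(X\) are needed to recover
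\(V \wedge \Phi X\).  If \(X\) has been suspended often enough then
all of these split stably, and theorem~\ref{th:main} comes from
passing that splitting to the image.

Two limits on theorem~\ref{th:main} should be stated.  The equivalence
is one of spectra, and we make no assertion about its effect on Lie
brackets.  Also, \(h\) must grow with \(V\), as we show in
section~\ref{sec:susp}; we do not determine its least value.

Section~\ref{sec:ingredients} collects the standard material on which
we rely.  In section~\ref{sec:tower} we study the tower above and
prove the main technical statement, proposition~\ref{prop:null}.
Section~\ref{sec:splitting} turns this into theorem~\ref{th:all}.  In
section~\ref{sec:susp} we prove theorem~\ref{th:susp}, which contains
theorem~\ref{th:main} and corollary~\ref{cor:groups}, and draw the
consequences for desuspension and convergence.
Section~\ref{sec:ops} explains what the splitting says about
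cohomology operations.

Our starting point is the paper of Stacey and Whitehouse~\cite{sw}.
For a complex orientable commutative ring spectrum \(F\) and odd
\(p\), they split \(K(n)_*(F)\) off the Morava K-theory of the spaces
of \(F\) as the image of an iterated homology suspension.  A related
splitting for \(BP\) appears in \cite{kst}.  Their idempotent combines
the suspension element of the Hopf ring with \([v_n]\).  The map \(s\)
of section~\ref{sec:tower} is modelled on it, and the term ``loop
height'' is borrowed from them.  We replace their use of the
\(p\)-series by a lemma of Goodwillie, applied in an opposite
category.

The functor \(\Phi\), its description by telescopes, and the natural
map \(\Phi X \to L \Sigma^\infty X\) are due to Bousfield and Kuhn
\cite{bous,guide}.  Characterisations of \(\Phi\) are discussed in
\cite{guide} and \cite{shi}.  The closest precedent for
theorem~\ref{th:main} is a theorem of Heuts~\cite{heuts}, that
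\(\Phi X \simeq \LL(X)\), without coefficients, when \(X\) is the
double suspension of a finite complex of type \(n\) with a
\(v_n\)-self-map.  The hypothesis on the type excludes spheres and,
for \(n \ge 2\), Moore spaces.  Arone and Mahowald~\cite{am} showed
that the periodic Goodwillie tower of a sphere is finite and
convergent, and Behrens and Rezk~\cite{br} described the result
\(K(n)\)-locally by Andr\'e-Quillen cohomology.  Brantner and
Heuts~\cite{bh} proved divergence for wedges of spheres and, at height
one, for Moore spaces.

We use three conventions.  First, all categories are
\(\infty\)-categories in the sense of \cite{ha}; limits, colimits and
natural transformations are to be read accordingly.  Second,
\(\map\) denotes the space of based maps and \(DA\) denotes the
Spanier-Whitehead dual of a finite based space \(A\).  Third, to say
that a natural transformation is \emph{null} means that it is null as
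a map of functors, which is stronger than being null at each object.

\section{Ingredients}
\label{sec:ingredients}

Nothing in this section is new.  We fix notation and state the results
that we shall quote.

\subsection{Periodic Homotopy Theory}

\paragraph{Local Spectra.}

Write \(\m{S}_*\) for based spaces, \(\fin\) for finite based spaces,
and \(\m{T}\) for \(T(n)\)-local spectra.  The last is a stable,
presentably symmetric monoidal category.  We write \(\bigoplus\) for
its coproduct, the localised wedge.  For any spectrum \(W\) and any
\(Z \in \m{T}\) we put \(W \otimes Z = L(W \wedge Z)\).  If \(W\) is
finite this is just \(W \wedge Z\), and if \(W\) is finite of type
greater than \(n\) it is zero.

Let \(V\) be a finite \(p\)-local spectrum of type \(n\).  By
\cite{hs}, it has a \(v_n\)-self-map \(v\), and the thick subcategory
which it generates contains every finite \(p\)-local spectrum of type
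at least \(n\).  We have \(V \wedge L Z \simeq v^{-1} V \wedge Z\).
Hence \(V \wedge -\), as a functor from \(\m{T}\) to spectra, detects
equivalences and preserves all limits and colimits.

\paragraph{The Bousfield-Kuhn Functor.}

Throughout, \(B\) is a finite based CW-complex whose suspension
spectrum is \(p\)-local of type \(n\), and
\(v \co \Sigma^d B \to B\), with \(d > 0\), is a map of spaces which
stabilises to a \(v_n\)-self-map.  Such pairs exist by \cite{hs} and
the Freudenthal theorem.

For a based space \(X\) let \(Y = \map(B,X)\).  The map
\(v^* \co Y \to \Omega^d Y\) is adjoint to a map
\(\Sigma^d Y \to Y\), and so defines a spectrum
\begin{equation}
\label{eq:phiv}
  \Phi_v X = \colim_r \Sigma^{-rd} \Sigma^\infty Y,
  \qquad
  \Omega^\infty \Phi_v X \simeq \colim_r \Omega^{rd} Y.
\end{equation}
Its homotopy groups are, by definition, \(v^{-1} \pi_*(X;B)\).  By
\cite{bous} and \cite[theorem 1.1]{guide} there is a functor
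\(\Phi \co \m{S}_* \to \m{T}\) with natural equivalences
\[
  \Phi \Omega^\infty \simeq L, \qquad DB \wedge \Phi \simeq \Phi_v.
\]
The second equivalence and \eqref{eq:phiv} show that \(\Phi\)
preserves finite limits and filtered colimits.  Applying \(\Phi\) to
\(X \to \Omega^\infty \Sigma^\infty X\) gives the stabilisation map
\[
  \eta \co \Phi X \to L \Sigma^\infty X.
\]
If \(\alpha \co X \to \Omega^\infty E\) has adjoint
\(\hat{\alpha} \co \Sigma^\infty X \to E\), then naturality gives
\begin{equation}
\label{eq:eta}
  \Phi \alpha \simeq L \hat{\alpha} \circ \eta.
\end{equation}

\subsection{Functors and Towers}

\paragraph{The Loop Tower.}

Let \(\m{F}\) be the category of functors \(\m{S}_* \to \m{T}\) which
are reduced (send a point to zero) and preserve filtered colimits.  It
is stable and presentable.  Its colimits and finite limits are formed
objectwise.

Applying \(F \in \m{F}\) to the square which defines \(\Omega X\)
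gives a natural map \(\Sigma F(\Omega X) \to F(X)\).  Put
\[
  F_k(X) = \Sigma^k F(\Omega^k X).
\]
We obtain maps \(\sigma \co F_{k+1} \to F_k\) by evaluating this
natural map at \(\Omega^k X\) and suspending \(k\) times.  We call
\(F_\bullet\) the \emph{loop tower} of \(F\).  It is an exact functor
of \(F\).  The composite \(\sigma^m \co F_{k+m} \to F_k\) is obtained
from \(\sigma^m \co F_m \to F_0\) by applying
\(\Sigma^k (-) \Omega^k\), so it is null if the latter is.

\paragraph{Moduli.}

A tower \(N_\bullet\) in a stable category has \emph{modulus at most}
\(c\) if every composite \(N_{k+c} \to N_k\) is null.

\begin{lemma}
\label{lem:modulus}
In a cofibre sequence of towers, the modulus of each term is at most
the sum of the moduli of the other two.
\end{lemma}

\begin{proof}
By rotation we need only treat the middle term of
\(N' \to N \to N''\).  Let the outer terms have moduli \(c'\) and
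\(c''\).  The map \(N_{k+c'+c''} \to N_{k+c'}\) becomes null in
\(N''_{k+c'}\), so it lifts to \(N'_{k+c'}\).  Its composite to
\(N_k\) therefore factors through the null map
\(N'_{k+c'} \to N'_k\).
\end{proof}

\paragraph{Coassembly.}

Let \(H\) be a reduced contravariant functor from \(\fin\) to
\(\m{F}\).  The based map \(A = \map(S^0, A) \to \map(H(A), H(S^0))\)
has as adjoint the \emph{coassembly map}
\[
  \gamma \co H(A) \to DA \wedge H(S^0).
\]
This is natural in \(A\) and \(H\), and is an equivalence for
\(A = S^0\).  It is an equivalence for all \(A\) if \(H\) takes
pushouts to pullbacks.  Our examples are
\[
  H(A) = F^A := F(\map(A,-)), \qquad F \in \m{F}.
\]
In particular, \(\gamma \co \Phi^A \to DA \wedge \Phi\) is an
equivalence.

\subsection{Calculus}

\paragraph{Goodwillie's Lemma.}

The following is the case of squares in \cite[lemma 1.9]{good}.  Rezk
gave a short proof in \cite{rezk}, and it is proved in this generality
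in \cite[lemma 6.1.1.26]{ha}.

\begin{lemma}[Goodwillie]
\label{lem:good}
Let \(H \co \m{C} \to \m{D}\) be a reduced functor between pointed
categories, where \(\m{C}\) has finite colimits and \(\m{D}\) has
finite limits.  For every pushout square \(\m{X}\) in \(\m{C}\), the
canonical map of squares \(H(\m{X}) \to \Omega H(\Sigma \m{X})\)
factors through a pullback square.
\end{lemma}

\paragraph{Layers.}

Write \(P_r F\) for the \(r\)-excisive approximation of a functor
\(F\) and \(D_r F\) for the fibre of \(P_r F \to P_{r-1} F\); see
\cite{good} and \cite[\S 6.1]{ha}.  The construction \(P_r\) commutes
with precomposition by \(\Sigma\).  It also commutes with
postcomposition by any functor that preserves finite limits and
sequential colimits, such as \(\Phi\) or \(W \otimes -\).  The \(r\)th
layer of the identity of \(\m{S}_*\) is
\(\Omega^\infty (\partial_r \wedge \Sigma^\infty X^{\wedge r})_{h
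\Sigma_r}\), so
\begin{equation}
\label{eq:layers}
  D_r \Phi (X) \simeq \DD_r(X) :=
  L (\partial_r \wedge \Sigma^\infty X^{\wedge r})_{h \Sigma_r}.
\end{equation}
The spectra \(\partial_r\) form the spectral Lie operad~\cite{ching},
which accounts for the name of \(\LL = \bigoplus_r \DD_r\).

As \(\m{T}\) is stable, \(P_r \co \m{F} \to \m{F}\) preserves
colimits.  Hence a colimit of \(r\)-homogeneous functors is
\(r\)-homogeneous.  Moreover, if \(H_r\) is \(r\)-homogeneous for each
\(r \ge 1\), then
\begin{equation}
\label{eq:sum}
  P_r \Big( \bigoplus_i H_i \Big) \simeq \bigoplus_{i \le r} H_i,
  \qquad
  D_r \Big( \bigoplus_i H_i \Big) \simeq H_r,
\end{equation}
naturally in the sequence \((H_r)\).

\subsection{Algebraic Structure of Loop Spaces}
\label{sec:bar}

Let \(\m{C}\) be a presentably symmetric monoidal category with unit
\(\one\).  For \(j \ge 1\), an augmented \(\EE_j\)-algebra \(R\) has a
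bar construction \(\BAR R = \one \otimes_R \one\).  This is an
augmented \(\EE_{j-1}\)-algebra, computed as a geometric realisation
of tensor powers of \(R\); see \cite[\S 5.2]{ha}.  The augmentation
gives a commutative square
\begin{equation}
\label{eq:barsquare}
\begin{array}{ccc}
  R \simeq R \otimes_R R & \longrightarrow &
  \one \otimes_R R \simeq \one \\
  \downarrow & & \downarrow \\
  \one \simeq R \otimes_R \one & \longrightarrow &
  \one \otimes_R \one = \BAR R.
\end{array}
\end{equation}
When \(\m{C}\) is stable this yields a natural map of augmentation
ideals, \(\Sigma \overline{R} \to \overline{\BAR R}\).  Symmetric
monoidal functors which preserve colimits commute with these
constructions, and with the formation of free algebras.

We need two facts about spaces, from \cite{may} and
\cite[\S 5.2.6]{ha}.
\begin{enumerate}
\item If \(X\) is \((j-1)\)-connected then
\(\BAR \Omega^j X \simeq \Omega^{j-1} X\), naturally and as
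\(\EE_{j-1}\)-algebras.  The square \eqref{eq:barsquare} is then the
pullback square defining \(\Omega(\Omega^{j-1} X)\).

\item If \(Z\) is connected then \(\Omega^j \Sigma^j Z\) is the free
\(\EE_j\)-algebra on the based space \(Z\), the basepoint serving as
the unit.
\end{enumerate}

\section{Analysing the Loop Tower}
\label{sec:tower}

From now on \(G = L \Sigma^\infty\), and \(C \in \m{F}\) is defined by
the cofibre sequence
\[
  \Phi \xrightarrow{\ \eta\ } G \to C.
\]
We shall show that the tower \(DB \wedge C_\bullet\) has finite
modulus.  The argument has two halves: a long enough composite in this
tower factors through a coassembly map, and that coassembly map is
null.

\subsection{Mapping Spaces}

The first half does not involve periodicity, and it applies to every
functor.

\begin{proposition}
\label{prop:coassembly}
Let \(F \in \m{F}\) and let \(A\) be a finite based CW-complex other
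than a point.  Put \(m = w(A) - 1\), with \(w\) as in \eqref{eq:w}.
Then
\[
  DA \wedge \sigma^m \co DA \wedge F_m \to DA \wedge F
\]
factors in \(\m{F}\) through \(\gamma \co F^A \to DA \wedge F\).
\end{proposition}

\begin{proof}
Let \(N_k(A)\) be the fibre of
\(\gamma \co (F_k)^A \to DA \wedge F_k\).  These form a tower,
contravariant in \(A\).  Denote its modulus by \(\mu(A)\).  We claim
that \(\mu(A) \le w(A) - 1\).

Regard \(A \mapsto F^A\) as a covariant functor
\(H \co \fin \to \m{F}^{\mathrm{op}}\).  Looping in
\(\m{F}^{\mathrm{op}}\) is suspension in \(\m{F}\), and
\(\map(\Sigma A, X) \simeq \Omega \map(A,X)\).  So the canonical map
\(H(A) \to \Omega H(\Sigma A)\), read in \(\m{F}\), is
\(\sigma \co (F_1)^A \to F^A\).  The map
\(\sigma \co (F_{k+1})^A \to (F_k)^A\) is the \(k\)-fold suspension of
the corresponding map for \(\Sigma^k A\).

Let \(\m{X}\) be a pushout square in \(\fin\).  We apply
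lemma~\ref{lem:good} to \(H\) and the pushout square
\(\Sigma^k \m{X}\).  It shows that
\((F_{k+1})^{\m{X}} \to (F_k)^{\m{X}}\) factors through a pushout
square in \(\m{F}\).  Since \(\m{F}\) is stable, the induced map of
total fibres is null.  The square \(D \m{X} \wedge F_k\) is a
pullback, so \(N_k(\m{X})\) has the same total fibre as
\((F_k)^{\m{X}}\).  Thus the total fibres of the squares
\(N_k(\m{X})\) form a tower of modulus at most one.

Take for \(\m{X}\) the square of a cofibre sequence
\(A' \to A \to A''\).  Let \(Z_\bullet\) be the fibre of
\(N_\bullet(A) \to N_\bullet(A')\).  We have just shown that the fibre
of \(N_\bullet(A'') \to Z_\bullet\) has modulus at most one.  By
lemma~\ref{lem:modulus},
\[
  \mu(A'') \le \mu(A') + \mu(A) + 1,
  \qquad
  \mu(A) \le \mu(A') + \mu(A'') + 1.
\]
The towers \(N_\bullet(*)\) and \(N_\bullet(S^0)\) are zero.  The
first inequality, applied to \(S^{j-1} \to * \to S^j\), therefore
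gives \(\mu(S^j) \le j = w(S^j) - 1\).  If \(A\) has more than one
cell besides the basepoint, remove a cell of top dimension \(j\) to
obtain \(A'\).  The second inequality and induction give
\[
  \mu(A) \le (w(A') - 1) + j + 1 = w(A) - 1,
\]
which proves the claim.

It follows that the composite
\(DA \wedge F_m \to DA \wedge F \to \Sigma N_0(A)\) is null, because
it factors through \(\Sigma N_m(A) \to \Sigma N_0(A)\).  So the first
map lifts to \(F^A\).
\end{proof}

\subsection{Telescopes}

Let \(H\) be a reduced contravariant functor from \(\fin\) to
\(\m{F}\).  It has canonical maps \(\Sigma H(\Sigma A) \to H(A)\).
Combining \(d\) of these with the self-map of \(B\) gives
\[
  s \co \Sigma^d H(B) \xrightarrow{\ v^*\ } \Sigma^d H(\Sigma^d B)
  \to H(B).
\]
Let \(\Tel(H) = \colim_r \Sigma^{-rd} H(B)\) be the telescope of
\(s\), formed in \(\m{F}\).  It is an exact functor of \(H\).  When
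\(H(A) = F^A\) we write it as \(\Tel(F)\).

\begin{lemma}
\label{lem:factor}
If \(H(A) = DA \wedge F\) for some \(F \in \m{F}\), then
\(H(B) \to \Tel(H)\) is an equivalence.  For any \(F \in \m{F}\), the
map \(\gamma \co F^B \to DB \wedge F\) factors through \(\Tel(F)\).
\end{lemma}

\begin{proof}
For \(H(A) = DA \wedge F\) the canonical maps are equivalences.  So is
\(v^*\), because the cofibre of \(v\) has type \(n+1\) and \(F\) takes
values in \(\m{T}\).  This gives the first statement.  For the second,
apply \(\Tel\) to the natural transformation
\(\gamma \co F^{(-)} \to D(-) \wedge F\).
\end{proof}

\begin{lemma}
\label{lem:tel}
The functor \(\Tel(C)\) is zero.
\end{lemma}

\begin{proof}
We must show that \(\Tel(\Phi) \to \Tel(G)\) is an equivalence.  As
\(\Phi^A \simeq DA \wedge \Phi\), lemma~\ref{lem:factor} shows that
\(\Phi^B \to \Tel(\Phi)\) is an equivalence.  So it is enough to
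consider the composite
\[
  \Phi^B \xrightarrow{\ \eta\ } G^B \to \Tel(G).
\]

Evaluate this at \(X\), and let \(Y = \map(B,X)\).  For the functor
\(G\), the map \(s\) is induced by the adjoint \(\Sigma^d Y \to Y\) of
\(v^*\).  Hence \(\Tel(G)(X) \simeq L \Phi_v X\).  By \eqref{eq:eta},
the composite is the result of applying \(\Phi\) to the canonical map
\[
  Y \to \Omega^\infty \Phi_v X \simeq \colim_r \Omega^{rd} Y.
\]
The maps in this colimit are the loops \(\Omega^{rd} v^*\).  Now
\(\Phi(v^*)\) is the equivalence \(Dv \wedge \Phi X\), and \(\Phi\)
preserves loops and filtered colimits.  So \(\Phi\) takes the
canonical map to an equivalence.
\end{proof}

\begin{proposition}
\label{prop:null}
For \(m = w(B) - 1\), the map
\(DB \wedge \sigma^m \co DB \wedge C_m \to DB \wedge C\) is null.
\end{proposition}

\begin{proof}
By proposition~\ref{prop:coassembly} it factors through \(\gamma\).
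By lemmas \ref{lem:factor} and \ref{lem:tel}, \(\gamma\) factors
through zero.
\end{proof}

Everything that follows depends on the coefficients only through this
property, so we give it a name.

\begin{defn}
\label{def:height}
The \emph{loop height} \(\ell(W)\) of a spectrum \(W\) is the least
\(m \ge 0\) for which
\(W \otimes \sigma^m \co W \otimes C_m \to W \otimes C\) is null.  It
is infinite if there is no such \(m\).
\end{defn}

Equivalently, \(\ell(W)\) is the modulus of \(W \otimes C_\bullet\).
It does not increase when \(W\) is shifted, replaced by a retract, or
smashed with another spectrum.  By lemma~\ref{lem:modulus} it is
subadditive in cofibre sequences.

\begin{examples}
\label{ex:height}
\begin{enumerate}
\item Proposition~\ref{prop:null} says that
\(\ell(DB) \le w(B) - 1\).  By the thick subcategory theorem, every
finite \(p\)-local spectrum of type \(n\) has finite loop height.

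\item The spectrum \(K(n)\) is a retract of a shift of
\(K(n) \wedge DB\), so \(\ell(K(n)) \le w(B) - 1\).

\item For \(n = 1\) and \(p\) odd, the Adams map exists on
\(B = S^2 \cup_p e^3\) by \cite{cn}.  So the mod \(p\) Moore spectrum
has loop height at most \(6\).
\end{enumerate}
\end{examples}

\section{Splitting the Loop Tower}
\label{sec:splitting}

As \(\Phi\) preserves loops, all the maps in its loop tower are
equivalences.  We use them to identify that tower with the constant
one.  This gives a cofibre sequence of towers
\begin{equation}
\label{eq:towers}
  \Phi \xrightarrow{\ \eta_k\ } G_k \to C_k,
  \qquad G_k(X) = \Sigma^k L \Sigma^\infty \Omega^k X,
\end{equation}
in which \(\sigma \eta_{k+1} \simeq \eta_k\).  We keep the names
\(\eta_k\) and \(\sigma\) after tensoring with a spectrum.

\subsection{Retractions}

\begin{proposition}
\label{prop:split}
Let \(W\) be a spectrum and let \(m \ge \ell(W)\) be an integer.  The
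following hold in \(\m{F}\).
\begin{enumerate}
\item There is a map \(\rho \co W \otimes G_m \to W \otimes \Phi\)
with \(\rho \eta_m \simeq 1\).

\item For every \(k \ge 0\), the map
\(\sigma^m \co W \otimes G_{k+m} \to W \otimes G_k\) factors through
\(\eta_k\).

\item There is a map
\(\lambda \co W \otimes G_{2m} \to W \otimes \Phi\) with
\(\eta_m \lambda \simeq \sigma^m\) and \(\lambda \eta_{2m} \simeq 1\).
\end{enumerate}
\end{proposition}

\begin{proof}
The connecting map \(\Sigma^{-1} W \otimes C_m \to W \otimes \Phi\) of
\eqref{eq:towers} is the composite of \(\sigma^m\) with the connecting
map at level zero.  It is therefore null, which gives (1).

The composite \(W \otimes G_{k+m} \to W \otimes G_k \to W \otimes C_k\)
factors through the null map \(W \otimes C_{k+m} \to W \otimes C_k\).
This gives (2).

For (3), take \(k = m\) in (2) to obtain \(\lambda\) with
\(\eta_m \lambda \simeq \sigma^m\).  Then
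\[
  \lambda \eta_{2m} \simeq \rho \eta_m \lambda \eta_{2m}
  \simeq \rho \sigma^m \eta_{2m} \simeq \rho \eta_m \simeq 1. \qedhere
\]
\end{proof}

With examples~\ref{ex:height}, this proves the assertions about \(V\)
and \(K(n)\) in theorem~\ref{th:all}.  For the latter we use that
\(K(n) \otimes LZ \simeq K(n) \wedge Z\).

\subsection{Limits}

The remaining assertion of theorem~\ref{th:all} involves no
coefficients.

\begin{proposition}
For every based space \(X\), the maps \(\eta_k\) induce an equivalence
\(\Phi X \to \lim_k G_k(X)\).
\end{proposition}

\begin{proof}
The cofibre is \(\lim_k C_k(X)\).  The functor \(DB \wedge -\)
preserves this limit, and the tower \(DB \wedge C_\bullet(X)\) has
finite modulus and hence zero limit.  As \(DB \wedge -\) detects
equivalences in \(\m{T}\), the cofibre is zero.
\end{proof}

\section{Iterated Suspensions}
\label{sec:susp}

\subsection{Weights}

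We shall use the stable splitting of Snaith~\cite{snaith} together
with its compatibility with evaluation.  We include a proof because we
need the statement at the level of functors.

\begin{lemma}
\label{lem:weights}
Let \(h > j \ge 1\).  For \(0 \le k \le j\) there are decompositions
\[
  G_k \circ \Sigma^h \simeq \bigoplus_{r \ge 1} H_{k,r}
\]
in \(\m{F}\), with \(H_{k,r}\) an \(r\)-homogeneous functor.  For
\(k < j\) they identify \(\sigma\) with a sum of maps
\(H_{k+1,r} \to H_{k,r}\).
\end{lemma}

\begin{proof}
To an augmented \(\EE_j\)-algebra \(R\) in a stable, presentably
symmetric monoidal category, section~\ref{sec:bar} associates the
natural sequence
\begin{equation}
\label{eq:bartower}
  \Sigma^j \overline{R} \to \Sigma^{j-1} \overline{\BAR R} \to
  \dotsb \to \overline{\BAR^j R}.
\end{equation}
The functor \(L \Sigma^\infty_+\) from spaces to \(\m{T}\) is
symmetric monoidal and preserves colimits.  So by the first fact in
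section~\ref{sec:bar}, for \(X = \Sigma^h K\) and
\(R = L \Sigma^\infty_+ \Omega^j X\) the sequence \eqref{eq:bartower}
is naturally identified with \(G_j(X) \to \dotsb \to G_0(X)\).

The space \(Z = \Sigma^{h-j} K\) is connected.  By the second fact in
section~\ref{sec:bar}, \(R\) is the free \(\EE_j\)-algebra on the
unital object \(\one \to L \Sigma^\infty_+ Z\), with augmentation
induced by \(Z \to *\).  As an object with unit and augmentation,
\(L \Sigma^\infty_+ Z\) is naturally \(\one \oplus M\), where
\(M = L \Sigma^\infty Z\).  Hence \(R\) is naturally the free algebra
\(\Free_j(M)\), with the augmentation that is zero on \(M\).

Let \(\m{T}^{\gr}\) be the category of objects of \(\m{T}\) graded by
a non-negative weight, with the graded tensor product.  Let \(M(1)\)
be \(M\) placed in weight one, and put \(R' = \Free_j(M(1))\).  The
direct sum functor \(\m{T}^{\gr} \to \m{T}\) is symmetric monoidal and
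preserves colimits.  It therefore carries the sequence
\eqref{eq:bartower} for \(R'\) to the sequence for \(R\).  Define
\(H_{k,r}(K)\) to be the weight \(r\) part of
\(\Sigma^k \overline{\BAR^{j-k} R'}\).  This vanishes for \(r = 0\),
and we have obtained decompositions which are respected by \(\sigma\).

It remains to check homogeneity.  The weight \(r\) part of a tensor
power of \(R'\) has the form
\(L(Q_+ \wedge M^{\wedge r})_{h \Sigma_r}\), for a
\(\Sigma_r\)-space \(Q\) which does not depend on \(K\).  This is an
\(r\)-homogeneous functor of \(K\).  The functor \(H_{k,r}\) is a
shift of an iterated geometric realisation of such functors, so it too
is \(r\)-homogeneous.
\end{proof}

\subsection{The Main Theorem}

\begin{theorem}
\label{th:susp}
Let \(W\) be a spectrum of finite loop height.  Let \(m \ge \ell(W)\)
be a positive integer and let \(h > 2m\).  Then there is an
equivalence
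\[
  \theta \co W \otimes \Phi(\Sigma^h K) \to
  \bigoplus_{r \ge 1} W \otimes \DD_r(\Sigma^h K),
\]
natural in the based space \(K\).  It identifies the map to the
\(r\)th stage \(W \otimes (P_r \Phi)(\Sigma^h K)\) of the Goodwillie
tower with the projection onto the first \(r\) summands, compatibly in
\(r\).
\end{theorem}

\begin{proof}
Consider the following three objects of \(\m{F}\):
\[
  \Psi = W \otimes \Phi \circ \Sigma^h, \qquad
  U = W \otimes G_{2m} \circ \Sigma^h, \qquad
  U' = W \otimes G_m \circ \Sigma^h.
\]
Write \(f \co U \to U'\) for \(\sigma^m\).
Proposition~\ref{prop:split} supplies the relations
\begin{equation}
\label{eq:relations}
  f \simeq \eta_m \lambda, \qquad
  \lambda \eta_{2m} \simeq 1, \qquad
  \rho \eta_m \simeq 1.
\end{equation}
For each \(K\) these imply that \(\eta_m\) maps \(\pi_* \Psi(K)\)
isomorphically onto the image of \(f_*\), and that the inverse is the
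restriction of \(\rho_*\).

Define a functor \(\gr \co \m{F} \to \m{F}\) by
\(\gr F = \bigoplus_{r \ge 1} D_r F\).  The relations
\eqref{eq:relations} persist after applying \(\gr\).  Therefore
\(\gr \rho\) maps the image of \((\gr f)_*\) isomorphically onto
\(\pi_* (\gr \Psi)(K)\).

By lemma~\ref{lem:weights} with \(j = 2m\), the map \(f\) is a sum
over \(r\) of maps between \(r\)-homogeneous functors.  So
\eqref{eq:sum} provides equivalences \(\kappa \co U \to \gr U\) and
\(\kappa' \co U' \to \gr U'\) with
\(\kappa' f \simeq (\gr f) \kappa\).  In particular \(\kappa'\)
carries the image of \(f_*\) isomorphically onto that of
\((\gr f)_*\).  Define \(\theta\) to be the composite
\[
  \Psi \xrightarrow{\ \eta_m\ } U' \xrightarrow{\ \kappa'\ } \gr U'
  \xrightarrow{\ \gr \rho\ } \gr \Psi.
\]
On homotopy groups it is the composite of three isomorphisms,
\[
  \pi_* \Psi(K) \cong \im f_* \cong \im (\gr f)_* \cong
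  \pi_* (\gr \Psi)(K),
\]
so it is an equivalence.

The construction \(D_r\) commutes with \(W \otimes -\) and with
precomposition by \(\Sigma^h\).  Thus \eqref{eq:layers} gives
\(D_r \Psi \simeq W \otimes \DD_r \circ \Sigma^h\), and \(\gr \Psi\)
is the stated sum.  The last assertion follows on applying \(P_r\) to
\(\theta\) and using \eqref{eq:sum}.
\end{proof}

Theorem~\ref{th:main} is the case \(W = V\).  For
corollary~\ref{cor:groups}, take \(W = DB\) and \(m = w(B) - 1\), and
recall that \(DB \wedge -\) takes sums in \(\m{T}\) to wedges of
spectra.  The case \(W = K(n)\) gives, in the same range,
\[
  K(n)_* \big( \Phi(\Sigma^h K) \big) \cong
  \bigoplus_{r \ge 1} K(n)_* \big( \DD_r(\Sigma^h K) \big).
\]

\subsection{Desuspension}

Fewer suspensions are needed to split off the first summand.  The
result is a periodic form of the Freudenthal theorem, with no
restriction on the dimension of the space or the degree of the class.

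\begin{corollary}
\label{cor:freud}
If \(m \ge \ell(W)\) then the stabilisation map
\[
  \eta \co W \otimes \Phi(\Sigma^m K) \to
  W \otimes L \Sigma^\infty \Sigma^m K
\]
has a section which is natural in \(K\).  In particular, let \(X\) be
a \((w(B) - 1)\)-fold suspension and let \(x\) be a stable map from a
suspension of \(B\) to \(X\).  Then \(x \circ v^r\) is represented by
a map of spaces for all large \(r\).
\end{corollary}

\begin{proof}
The unit \(K \to \Omega^m \Sigma^m K\) gives a natural section of
\(\sigma^m \co G_m(\Sigma^m K) \to G(\Sigma^m K)\).  After tensoring
with \(W\), the map \(\sigma^m\) factors through \(\eta\) by
proposition~\ref{prop:split}(2).  For \(W = DB\) we conclude that
\(v^{-1} \pi_*(X;B) \to
v^{-1} \pi_*(\Omega^\infty \Sigma^\infty X; B)\) is onto, which is the
last statement.
\end{proof}

The dependence on the coefficients cannot be removed.  Take \(n = 1\)
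and \(p\) odd, and write \(S/p^i\) for the Moore spectrum.  Then
\(\Phi S^{2j+1} \simeq L \Sigma^{2j} S/p^j\); see \cite{thom} and
\cite{bous99}.  This spectrum is annihilated by \(p^j\), whereas
\(L(S/p^i)\) is not when \(i > j\).  So for \(V = S/p^i\), both
theorem~\ref{th:main} and corollary~\ref{cor:freud} fail on
\(S^{2j+1}\) whenever \(j < i\).  Together with
examples~\ref{ex:height}(3) and subadditivity, this gives
\[
  2i \le \ell(S/p^i) \le 6i.
\]

\subsection{Convergence}

We say that the periodic Goodwillie tower \emph{converges} at \(X\) if
\(\Phi X \to \lim_r (P_r \Phi)(X)\) is an equivalence.  This condition
involves no coefficients.

\begin{corollary}
\label{cor:conv}
Let \(X = \Sigma^h K\) with \(h \ge 2 w(B) - 1\).
\begin{enumerate}
\item The periodic Goodwillie tower converges at \(X\) if and only if
\(\DD_r(X)\) is zero for all but finitely many \(r\).

\item If \(p\) is odd and \(K\) is finite, this happens if and only if
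\(\rkn_*(K)\) has dimension at most one over \(K(n)_*\).
\end{enumerate}
\end{corollary}

\begin{proof}
Convergence may be tested after smashing with \(DB\).  By
theorem~\ref{th:susp}, the map to be tested is then the one from the
wedge of the spectra \(DB \wedge \DD_r(X)\) to their product.  This is
an equivalence exactly when, in each degree, only finitely many of
these spectra have non-zero homotopy.  Their homotopy groups all have
period \(d\), which proves (1).

For (2), put \(J = \rkn_*(X)\).  If \(J = 0\) then \(X\), being
finite, is \(T(n)\)-acyclic and all the layers vanish.

Suppose that \(J\) has dimension one, and let \(E_n\) be Morava
E-theory.  By \cite[proposition 8.4]{hst} there is an equivalence of
\(E_n\)-modules \(L_{K(n)}(E_n \wedge X) \simeq \Sigma^j E_n\), and we
may take \(j \ge 2\).  Completed base change to \(E_n\) is symmetric
monoidal and preserves colimits, so
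\[
  L_{K(n)}(E_n \wedge \DD_r(X)) \simeq L_{K(n)}(E_n \wedge \DD_r(S^j)).
\]
By \cite{am}, \(\DD_r(S^j)\) is zero for \(r > 2p^n\).  So
\(\DD_r(X)\) is \(K(n)\)-acyclic for these \(r\).  It is also
dualisable in \(\m{T}\), since it is formed from the homotopy orbits
of a finite spectrum and Tate constructions for finite groups vanish
in \(\m{T}\) by \cite{tate}.  Its endomorphism ring spectrum is
therefore \(K(n)\)-acyclic.  A \(K(n)\)-acyclic ring spectrum is
\(T(n)\)-acyclic \cite[lemma 2.3]{lmmt}, so \(\DD_r(X)\) is zero.

Suppose finally that \(J\) contains independent homogeneous elements
\(x\) and \(y\), and let \(r\) be prime to \(p\).  The spectrum
\(\partial_r\) is a wedge of spheres of dimension \(1 - r\).  Its
homology is the Lie representation \(\Lie(r)\) twisted by the
sign~\cite{ching}.  This representation is free over \(\Sigma_{r-1}\),
a subgroup of index prime to \(p\), so its reduction modulo \(p\) is
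projective over \(\Sigma_r\).  The homotopy orbit spectral sequence
therefore collapses.  As \(p\) is odd the K\"unneth isomorphism is
symmetric, so up to a shift
\[
  K(n)_*(\DD_r(X)) \cong
  \Lie(r) \otimes_{\Sigma_r} (\Sigma^{-1} J)^{\otimes r}.
\]
The bracket \([x,[x, \dotsc, [x,y] \dotsb ]]\) of length \(r\) is a
non-zero element of this group, because its image in the tensor
algebra contains \(x^{r-1} y\) with coefficient one.  Thus infinitely
many layers are non-zero.
\end{proof}

\section{Cohomology Operations}
\label{sec:ops}

We end by returning to the setting of \cite{sw}.  Dualising
proposition~\ref{prop:null} describes what remains of a cohomology
class of an arbitrary space after repeated looping.

\begin{theorem}
\label{th:ops}
Let \(E\) be a \(T(n)\)-local ring spectrum of finite loop height,
such as \(K(n)\), and let \(m \ge \ell(E)\).  Let
\(\alpha, \beta \co X \to \Omega^\infty \Sigma^l E\) be based maps
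from any space.  Then \(\Omega^m \alpha \simeq \Omega^m \beta\) if and
only if \(\Phi \alpha \simeq \Phi \beta\).
\end{theorem}

\begin{proof}
One direction holds because \(\Phi\) preserves loops.  For the other,
let \(g \co G(X) \to \Sigma^l E\) be the difference of the adjoints of
\(\alpha\) and \(\beta\).  By \eqref{eq:eta}, \(g \eta\) is null, so
\(g\) factors through \(C(X)\).  Using the multiplication of \(E\), it
factors further through \(E \otimes C(X)\).  Hence
\(g \sigma^m \co G_m(X) \to \Sigma^l E\) factors through the null map
\(E \otimes C_m(X) \to E \otimes C(X)\).  But \(g \sigma^m\) is
adjoint to \(\Omega^m \alpha - \Omega^m \beta\).
\end{proof}

If \(X = \Omega^\infty F\) for a spectrum \(F\), we may take for
\(\beta\) the infinite loop map induced by
\(F \to L F \xrightarrow{\Phi \alpha} \Sigma^l E\).  Thus
\(\Omega^m \alpha\) is an infinite loop map, and its delooping is
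supplied by the Bousfield-Kuhn functor.  For \(E = K(n)\), \(p\) odd,
and \(F\) a complex orientable commutative ring spectrum, this is the
theorem of Stacey and Whitehouse.  In that case they obtain the
explicit bound \(2 \frac{p^n - 1}{p - 1} + 1\) on the number of loops,
which our argument does not recover.

\end{document}
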